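\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dist}{\operatorname{dist}}

\title{Tangent flows through conical singularities of mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the tangent flow at an asymptotically conical singularity of mean curvature flow in $\R^3$ is unique after the singular time, as well as before it. For positive times it is generated by a single smooth self-expander. No stability, nondegeneracy or integrability is assumed of the shrinker or the expander. The result holds in all dimensions if the expanders arising in the blowup are smooth.
\end{abstract}

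\tableofcontents

\section{Introduction}

Hypersurfaces $M_t\subset\R^{n+1}$ move by mean curvature flow if their velocity is the mean curvature vector $H$. Singularities form in finite time, and the flow can be continued past them in a weak sense. A tangent flow at the origin of space-time is a limit of rescalings
\[
\lambda_iM_{\lambda_i^{-2}t},\qquad\lambda_i\to\infty,\qquad t\in\R .
\]
For $t<0$ it is self-shrinking \cite{Hu,Il}, and it describes how the singularity forms. For $t>0$ it describes how the singularity is resolved. The uniqueness problem asks whether the limit is independent of the sequence; see \cite[Conjecture 5.2]{Ha}.

Much is known for negative times. Uniqueness was proved by Schulze \cite{Sc} for compact shrinkers, by Colding--Minicozzi \cite{CM} for cylinders, and by Chodosh--Schulze \cite{CS} for asymptotically conical shrinkers. Ghosh \cite{Gh} and Bamler--Lai \cite{BL} gave new proofs for cylinders. The preprint \cite{OA} proves uniqueness for negative times at the first singular time of every closed embedded surface in $\R^3$.

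Compact and cylindrical tangent flows are empty for positive times. At a conical singularity they are not, and their past does not determine their future, because a cone can have many evolutions. Chodosh--Daniels-Holgate--Schulze \cite{CDS} showed for $2\le n\le6$ that the two outermost flows are modeled on the outermost expanders of the cone. For flows that start exactly from a cone, Bernstein--Wang \cite{BW} showed that blowups are self-expanding, and Deruelle--Schulze \cite{DS} studied the same monotone quantity, the relative expander entropy. We prove uniqueness for flows that pass through a conical singularity, whichever continuation they take.

\begin{thm}\label{main}
Let $\mathcal M$ be an almost regular mean curvature flow in $\R^3$, in the sense of Bamler--Kleiner \cite{BK}, starting from a closed embedded surface. Suppose that some tangent flow at a point $X$ is given for $t<0$ by an asymptotically conical shrinker $\Sigma$. Then there is a smooth embedded expander $E$ such that every tangent flow at $X$ is
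\[
\sqrt{-t}\,\Sigma\quad(t<0),\qquad\sqrt t\,E\quad(t>0),
\]
with multiplicity one.
\end{thm}

Thus in $\R^3$ the whole tangent flow is unique, except possibly at shrinkers that have a cylindrical end but are not cylinders. Ilmanen conjectured that no such shrinkers exist. We do not treat them. Theorem \ref{main} follows from the next result.

\begin{thm}\label{general}
Let $\mathcal M$ be a unit-regular integral Brakke flow of hypersurfaces in $\R^{n+1}$ with bounded area ratios. Suppose that some tangent flow at $(0,0)$ is $\sqrt{-t}\,\Sigma$ with multiplicity one for $t<0$, where $\Sigma$ is a smooth asymptotically conical shrinker. Assume also:
\begin{itemize}
\item[(R)] if a tangent flow at $(0,0)$ is self-expanding on an interval of positive times, then the expander is smooth, embedded and of multiplicity one.
\end{itemize}
Then the tangent flow at $(0,0)$ is unique, and it is self-expanding for $t>0$.
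\end{thm}

By Allard's theorem, (R) holds whenever the entropy of $\Sigma$ is less than $2$ and less than the density of every nonflat stationary integral hypercone.

A \L ojasiewicz inequality for expanders does not suffice for these theorems. At scale $e^{-\tau/2}$ the singular time slice is known to approach its cone only at a rate $\tau^{-\alpha}$, with $\alpha$ small. If the cone has a continuum of expanders, this non-integrable perturbation can push the flow along the continuum for an infinite distance. For example, the curve $q(\tau)=\tau^{-1/2}(\cos\log\tau,\sin\log\tau)$ has finite length, but the solutions of
\[
\theta'=\partial_\theta\big(q_1\cos\theta+q_2\sin\theta\big)
\]
wind around the circle forever. We must therefore show that the way in which a singularity forms does not oscillate.

Following the approach of \cite{Sz,Gh}, we compare $\mathcal M$ before the singular time with a finite-dimensional family of flows near $\Sigma$. The parameter of the best comparison flow solves an analytic gradient system up to a small error. We prove that any such curve agrees, up to an integrable error, with a curve in a Hardy field [Proposition \ref{approx}]. After the singular time we compare $\mathcal M$ with a finite-dimensional family of approximate expanders. Their parameter follows a time-dependent gradient system with coefficients in that Hardy field, and such trajectories have finite length [Proposition \ref{length}].

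These two propositions build on Kurdyka's gradient inequality \cite{Ku}, the talweg method \cite{DK,DD}, the proof of Thom's gradient conjecture \cite{KMP}, and standard arguments for Hardy fields \cite{Ro,ADH}. Proposition \ref{approx} is related to the non-oscillation conjecture for gradient trajectories. We need both propositions with error terms, and we prove them in full. High order finite-dimensional reductions near a shrinker also appear in \cite{BL,OA}.

The paper is organized as follows. Section 2 states the two propositions, and Section 3 describes the flow along the ends. Section 4 treats negative times. In Section 5 we construct the comparison expanders and show that every tangent flow is self-expanding for $t>0$. Section 6 proves the theorems. The appendix contains the finite-dimensional arguments.

\section{Preliminaries}

In Sections 2--6 we assume the hypotheses of Theorem \ref{general}. Tangent flows are regarded as measures on space-time. Let $\mathscr C$ be the asymptotic cone of $\Sigma$, let $r=|x|$, and let $\omega=x/r$. The rescaled flows before and after the singular time are
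\[
M^-_\tau=e^{\tau/2}M_{-e^{-\tau}},\qquad M^+_\tau=e^{\tau/2}M_{e^{-\tau}} .
\]
In the time $\sigma=-\tau$, the second has velocity $H-\frac12x^\perp$. We denote the scalar normal velocity by $v$. Expanders satisfy $v=0$. The linearization of $v$ at an expander $E$ is
\[
L_E=\Delta+\tfrac12x\cdot\nabla+|A|^2-\tfrac12 ,
\]
which is self-adjoint with discrete spectrum in $L^2(e^{r^2/4})$.

We use the uniqueness theorem of \cite{CS} together with the rate of convergence proved there.

\begin{thm}[Chodosh--Schulze]\label{CSthm}
The hypersurfaces $M^-_\tau$ converge locally smoothly to $\Sigma$. There is $\alpha\in(0,1)$ such that the graph function is $O(\tau^{-\alpha})$ in $L^2$ on each compact subset of $\Sigma$.
\end{thm}

\emph{Definable} means definable in the o-minimal structure $\R_{\rm an}$, that is, globally subanalytic \cite{DM}. By a \emph{Hardy field} we mean a set $K$ of eventually $C^1$ germs at $+\infty$ that contains the identity and is closed under differentiation and under composition with definable functions of several variables. Each element of $K$ is eventually monotone and of constant sign. In particular, the derivative of a bounded element is integrable. We use l'H\^opital's rule in $K$ freely.

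By Zorn's lemma, we fix a Hardy field $K$ that is maximal among those in which every finite tuple lies in a finitely generated Hardy field. It is closed under integration, $\exp$ and $\log$ [Lemma \ref{closure}].

\begin{prop}\label{length}
Let $Z\subset\R^m$ be compact, connected and definable. Let $G(z,p)$ be definable and $C^1$ for $z$ near $Z$, and let $p\in K^l$. Suppose that a $C^1$ curve $z(t)\in Z$ satisfies
\[
\nabla_zG\cdot z'\ge ck^2-hk,\qquad|z'|\le C(k+h),
\]
where $k=|\nabla_zG(z(t),p(t))|$, $c>0$, and $h\in K$ is integrable. Then $z$ has finite length.
\end{prop}

\begin{prop}\label{approx}
Let $f$ be an analytic function and $g$ an analytic Riemannian metric near $0\in\R^m$. Suppose that $b(t)\to0$ and $b'=-\nabla^gf(b)+O(t^{-4})$. Then $b=\gamma+O(t^{-2})$ for some $\gamma\in K^m$.
\end{prop}

\section{Graphical representation}

Every tangent flow is unit-regular and equals $\sqrt{-t}\,\Sigma$ for $t<0$. By pseudolocality \cite{INS} and local regularity \cite{Wh}, there are $R_0,\delta>0$ with the following property. In the region $R_0\sqrt{|t|}\le r\le\delta$, for both signs of $t$, the flow $\mathcal M$ is the normal graph over $\mathscr C$ of a function $u$ with
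\begin{equation}\label{ext}
|\nabla^j\partial_t^lu|\le C_{j,l}\,r^{1-j-2l}.
\end{equation}
We can make $|u|/r+|\nabla u|$ as small as we wish by increasing $R_0$ and decreasing $\delta$. The same estimates hold for every tangent flow on $r\ge R_0\sqrt{|t|}$.

Write $U$ and $w$ for the heights of $M_\tau^-$ and $M_\tau^+$ over $\mathscr C$. They satisfy
\begin{equation}\label{graph}
\partial_\tau U=Q(U)-\tfrac12(r\partial_rU-U),\qquad
\partial_\sigma w=Q(w)+\tfrac12(r\partial_rw-w).
\end{equation}
Here $Q(U)=a\cdot\nabla^2U+r^{-1}a_0$, where $a$ and $a_0$ are smooth in $\omega$ and analytic in $(U/r,\nabla U)$. By \eqref{ext}, at the same value of $\tau$,
\begin{equation}\label{across}
|w-U|+r|\nabla(w-U)|\le C/r .
\end{equation}
To write a hypersurface globally as a graph over $\Sigma$ or over an expander, we use a transversal vector field that equals the normal of $\mathscr C$ on the ends.

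Differences of solutions of \eqref{graph}, and their time derivatives, solve linear equations with operators of the form
\[
\mathcal L_\mp=a\cdot\nabla^2+O(r^{-1})\cdot\nabla+O(r^{-2})\mp\tfrac12(r\partial_r-1),
\]
where $a$ is close to the metric. For $r$ large, depending on $\beta$,
\begin{equation}\label{barriers}
\begin{gathered}
\mathcal L_-r^\beta\le-\tfrac{\beta-1}4r^\beta\quad(\beta>1),\qquad
\mathcal L_+r^\beta\le-\tfrac{1-\beta}4r^\beta\quad(\beta<1),\\
\mathcal L_+e^{-r^2/5}\le-e^{-r^2/5}.
\end{gathered}
\end{equation}

\begin{lemma}\label{decay}
Let $\beta<1$, and let $a\ge0$ be small. Suppose that for all $\sigma\in\R$ and $r\ge R_0$,
\[
|u|\le e^{a|\sigma|}r^\beta,\qquad|(\partial_\sigma-\mathcal L_+)u|\le e^{a|\sigma|}e^{-r^2/5}.
\]
Then $|u|\le Ce^{a|\sigma|}e^{-r^2/5}$.
\end{lemma}

\begin{proof}
Take $\beta<\beta'<1$ and a small $a'>a$. Compare $\pm u$ with
\[
C\cosh(a\sigma)e^{-r^2/5}+\epsilon\cosh(a'\sigma)r^{\beta'},
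\]
and let $\epsilon\to0$.
\end{proof}

Interior estimates give the same decay for derivatives, up to powers of $r$. Note that $e^{-r^2/5}\in L^2(e^{r^2/4})$.

\section{The comparison flows}

Write the rescaled flow of graphs over $\Sigma$ as $\partial_\tau U=\mathcal N(U)$, with $U_0$ representing $\Sigma$. The linearization $L$ at $U_0$ is conjugate to the stability operator of $\Sigma$. It is self-adjoint with discrete spectrum in a Gaussian $L^2$ space. Let $\varphi_1,\dots,\varphi_m$ be a basis of its kernel.

Let $\mathcal P$ be the space of smooth functions that have on the ends a termwise differentiable asymptotic expansion
\[
\sum_{j\ge0}r^{1-2j}P_j(\omega,\log r),
\]
where each $P_j$ is polynomial in $\log r$. Since $\sqrt{-t}\,\Sigma$ is smooth up to $t=0$ away from the origin, $U_0\in\mathcal P$ and its leading term vanishes.

\begin{lemma}\label{solve}
If $F\in\mathcal P$ and $u\in L^2$ solves $Lu=F$, then $u\in\mathcal P$.
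\end{lemma}

\begin{proof}
The operator $r\partial_r-1$ is surjective on functions of the form $r^{1-2j}P(\omega,\log r)$, and the other terms of $L$ lower the order by two. So there is a formal solution. After subtracting a function with this expansion, we may assume that $F$ decays faster than every power of $r$, with all its derivatives.

The Dirichlet problem outside a large ball is coercive, and $L(r-1)\le-\frac14$ there. Exhaustion and uniqueness give $|u|\le Cr$. Hence $\sqrt{-t}\,u(x/\sqrt{-t})$ is bounded on an annulus. It solves a uniformly parabolic equation whose coefficients and source are smooth up to $t=0$, so it is smooth up to $t=0$. Its Taylor series in $t$ gives the expansion.
\end{proof}

Fix $N$ with $\alpha N\ge9$. We construct polynomials of degree $N$ in $b\in\R^m$,
\[
U_b=U_0+\sum b_i\varphi_i+\sum_{|I|\ge2}b^IU_I,\qquad V(b)=O(|b|^2),
\]
with $U_I\in\mathcal P$, such that
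\begin{equation}\label{formal}
\mathcal N(U_b)-\partial_bU_b\cdot V(b)=O\big(|b|^{N+1}(1+r)^{3/2}\big).
\end{equation}
The coefficient of $b^I$ gives an equation $LU_I=\sum_iV_{I,i}\varphi_i+F_I$, where $F_I\in\mathcal P$ is determined by lower orders. Choose $V_I$ to make the right side orthogonal to $\ker L$, and apply Lemma \ref{solve}. The coefficients $U_I$ grow at most like $r$ times a power of $\log r$. Thus \eqref{formal} holds when $|b|=O(\tau^{-\alpha})$ and $r\le\tau^8$.

Let $f$ be the Taylor polynomial of degree $N+1$ of the Gaussian area of the graph of $U_b$. Let $g_{ij}$ be the Taylor polynomial of degree $N$ of the Gaussian inner product of its normal variations in the directions $b_i$ and $b_j$. The Taylor coefficients are convergent integrals, and $g(0)$ is positive definite. The first variation formula and \eqref{formal} give
\begin{equation}\label{gradient}
V=-\nabla^gf+O(|b|^{N+1}).
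\end{equation}

Choose compactly supported functions $\psi_i$ with $\langle\psi_i,\varphi_j\rangle=\delta_{ij}$. Define $b(\tau)$ by requiring
\[
D=U(\tau)-U_{b(\tau)}
\]
to be orthogonal to every $\psi_i$. By Theorem \ref{CSthm}, $b=O(\tau^{-\alpha})$.

\begin{prop}\label{follow}
We have $b'=V(b)+O(\tau^{-8})$, and $|D|\le C\tau^{-8}(1+r)^2$ for $r\le\tau^8$.
\end{prop}

\begin{proof}
Set $e=b'-V(b)$ and $\nu(\tau)=\sup_{r\le\tau^8}|D|/(1+r)^2$. The function $\nu$ is bounded, and
\[
\partial_\tau D=\mathcal LD-\partial_bU_b\cdot e+O\big(\tau^{-8}(1+r)^2\big).
\]
The operator $\mathcal L$ converges locally smoothly to $L$, and on the ends it has the form $\mathcal L_-$. Pairing with $\psi_i$ and integrating by parts gives $|e|\le C(\nu+\tau^{-8})$. It remains to bound $\tau^8\nu$.

Suppose that $\tau_j^8\nu(\tau_j)\to\infty$. Fix $a>0$ small, and less than the absolute value of every nonzero eigenvalue of $L$. Replace $\tau_j$ by a maximum point of $e^{-a|\tau-\tau_j|}\nu(\tau)$. This moves it by $O(\log\tau_j)$. We then have, in addition,
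\[
\nu(\tau_j+s)\le e^{a|s|}\nu(\tau_j).
\]
Divide $D$ and $e$ by $\nu(\tau_j)$. On $r=\tau^8$ we have $|D|\le Cr$, so the normalized difference is $o(1)r^2$ there. On the ends, for $s\ge-T$, use the barrier
\[
C\cosh(as)r^{3/2}+\big(Ce^{-aT}e^{-2as}+o(1)\big)r^2 .
\]
It shows that the supremum defining $\nu(\tau_j)$ is attained in a fixed compact set.

We therefore obtain a nonzero limit $D_\infty$ with $\partial_sD_\infty=LD_\infty-\sum e_i(s)\varphi_i$. The function $D_\infty+\sum(\int_0^se_i)\varphi_i$ solves $\partial_su=Lu$ on $\R$, and its norm is $O(e^{a|s|})$. By the choice of $a$ it lies in $\ker L$. Hence $D_\infty(s)\in\ker L$. Since $D_\infty(s)$ is orthogonal to the $\psi_i$, it vanishes. This is a contradiction.
\end{proof}

From now on set
\[
h=\tau^{-1-\alpha/2},\qquad\beta=1-\alpha/8 .
\]
We may take $\alpha$ rational, so that $h\in K$.

\begin{cor}\label{boundary}
There are smooth functions $c_1,\dots,c_l$ on the link of $\mathscr C$ and a curve $q\in K^l$ with $q\to0$ such that, writing $c_q=\sum q_ic_i$, the hypersurface $M^+_\tau$ satisfies
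\begin{align*}
|w-rc_{q(\tau)}|&\le Chr^\beta&&\text{on }r=\tau^2,\\
|v|&\le C+Chr^\beta&&\text{on }R_0\le r\le\tau^2 .
\end{align*}
In particular $|v|\le Chr^\beta$ on $r=\tau^2$.
\end{cor}

\begin{proof}
By \eqref{gradient} and Propositions \ref{follow} and \ref{approx}, we have $b=\gamma+O(\tau^{-2})$ with $\gamma\in K^m$. The germ $V(\gamma)$ lies in $K^m$, and its integral from $\tau$ to $\infty$ is $O(\tau^{-\alpha})$. Hence $V(\gamma)$, and so $V(b)$, is $O(\tau^{-1-\alpha})$.

For $r\le\tau^2$, Proposition \ref{follow} and interpolation with \eqref{ext} give $|D|+r|\nabla D|\le C$. By \eqref{across}, also
\[
|w-U_b|+r|\nabla(w-U_b)|\le C .
\]
On $r=\tau^2$, the leading term of $U_b/r$ is a finite sum of fixed functions of $\omega$, with coefficients $b^I(\log\tau)^j$, $I\ne0$. Let the entries of $q$ be the germs $\gamma^I(\log\tau)^j$. Then $w-rc_q$ is bounded there by a power of $\log\tau$, whereas $hr^\beta=\tau^{1-3\alpha/4}$.

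Finally, \eqref{graph} and \eqref{formal} give
\[
\partial_\sigma w=\tfrac12(r\partial_rU_b-U_b)+O(1)=-\partial_bU_b\cdot V(b)+O(1).
\]
This proves the second estimate.
\end{proof}

\section{The comparison expanders}

We first recall the relative expander entropy of \cite{BW,DS}, in the simple form that we need. Fix an expanding end $E_*$ asymptotic to $\mathscr C$. One exists by \cite{Di}. Let $N_\sigma$ be the rescaled positive time part of a tangent flow. By Lemma \ref{decay}, outside a fixed ball $N_\sigma$ is a normal graph over $E_*$ of size $O(e^{-r^2/5})$, uniformly over all tangent flows and all $\sigma$.

Let $\zeta_R$ be a cutoff at radius $R$ that is constant along short normals to $E_*$. Set
\[
\mathcal E(N)=\lim_{R\to\infty}\Big(\int_N\zeta_Re^{r^2/4}-\int_{E_*}\zeta_Re^{r^2/4}\Big).
\]
Since $E_*$ is an expander, the difference of the two integrands on the ends is quadratic in the graph function and its gradient. The limit therefore exists, uniformly in $N$.

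The cutoff term in Brakke's inequality is also quadratic, so $\mathcal E(N_\sigma)$ is nonincreasing. Suppose that it is constant on an interval. Then $v=0$ there, so the weighted mass against every nonnegative test function is nonincreasing. Its renormalized total is constant, and therefore $N_\sigma$ is independent of $\sigma$ on that interval. By (R) it is a smooth expander.

\begin{prop}\label{family}
Let $\Omega$ be a compact connected set of smooth expanders, each a time slice of a tangent flow. There are observations
\[
P_i(N)=\int_N\phi_i,\qquad1\le i\le k,
\]
with each $\phi_i$ a polynomial times $e^{-r^2}$, that have the following properties. Define $\chi_i=\chi_i(N)$ by $\delta P_i(u)=\int_N\chi_iu\,e^{r^2/4}$.
\begin{enumerate}
\item For each $E\in\Omega$, the operator $\mathcal A_E=L_E-\sum_i\chi_i\,\delta P_i$ is negative definite.
\item The map $P=(P_1,\dots,P_k)$ is injective on $\Omega$.
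\item For $\theta$ in a neighborhood of $P(\Omega)$ and small $q\in\R^l$, there are hypersurfaces $W=W(\theta,q)$, depending analytically on $(\theta,q)$, such that $W(P(E),0)=E$ for $E\in\Omega$. Their height on the ends is $rc_q+O(1)$, and
\begin{equation}\label{W}
v(W)=\sum_i\big(P_i(W)-\theta_i\big)\chi_i(W).
\end{equation}
\item There is an analytic function $G(\theta,q)$ with $\nabla_\theta G=\theta-P(W)$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that $u\in L^2(e^{r^2/4})$ is annihilated by the first variations of all observations of this type. Then the tempered distribution $\phi\mapsto\int_E(\partial_\nu\phi-\phi H\cdot\nu)u$ vanishes on the Hermite functions, so $u=0$. Since $L_E$ has discrete spectrum bounded above, finitely many observations, multiplied by a large constant, give (1) at $E$. This condition is open in $E$, and it persists when observations are added. Compactness gives (1) on $\Omega$.

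Fix $E\in\Omega$, and let
\[
X=\{u\in C^{2,1/2}(E):r\partial_ru\in C^{0,1/2}\text{ on the ends}\}.
\]
The operator $\Delta+\frac12x\cdot\nabla-\frac12$ is an isomorphism from $X$ to $C^{0,1/2}$. Indeed, the maximum principle bounds $\sup|u|$. The function $\sqrt t\,u(x/\sqrt t)$ solves an inhomogeneous heat equation, so the parabolic Schauder estimates in the space variables \cite{Br} bound the other derivatives.

It follows that $\mathcal A_E$ is Fredholm of index zero. It is injective by Lemma \ref{decay} and (1). Now consider graphs over $E$ of functions $rc_q+u$, where $u\in X$ and $rc_q$ is cut off near the origin. In the form \eqref{graph}, equation \eqref{W} is an analytic equation with values in $C^{0,1/2}$, because $r\partial_r-1$ annihilates $rc_q$. The implicit function theorem gives a locally unique solution $W(\theta,q)$.

By Lemma \ref{decay}, elements of $\Omega$ that are close on compact sets are close in $X$. Every expander $E'$ close to $E$ in $X$ equals $W(P(E'),0)$, so $P$ is locally injective on $\Omega$. Finitely many more observations give (2). By (2) and local uniqueness, the local solutions agree near $P(\Omega)$. This proves (3).

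For fixed $q$, all the hypersurfaces $W(\theta,q)$ have the same asymptotic cone, and $v(W)=O(e^{-r^2})$. We may therefore define their entropy $\mathcal E_q$ relative to $W(\theta_0,q)$, for a fixed $\theta_0$, as above. Set
\[
G(\theta,q)=\mathcal E_q(W)+\tfrac12|P(W)-\theta|^2-\tfrac12|P(W(\theta_0,q))-\theta_0|^2 .
\]
The variations $\partial_\theta W$ decay by Lemma \ref{decay}. Equation \eqref{W} says that $W$ is critical for $\mathcal E_q+\frac12|P-\theta|^2$. Hence $\nabla_\theta G=\theta-P(W)$. This gradient is analytic and $G(\theta_0,q)=0$, so $G$ is analytic.
\end{proof}

\begin{prop}\label{expanding}
Every tangent flow is $\sqrt t\,E$ for $t>0$, for some smooth expander $E$ of multiplicity one.
\end{prop}

\begin{proof}
Apply Proposition \ref{family} to a single smooth expander $E$ occurring in a tangent flow. Nearby expanders give critical points of the analytic function $G(\cdot,0)$, so they have the same entropy as $E$. By separability, the smooth expanders occurring in tangent flows have only countably many entropies.

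The function $\int_0^1\mathcal E(N_\sigma)\,d\sigma$ is continuous on the compact set of tangent flows. Extend it continuously to the closure of the set of all rescalings of $\mathcal M$. Let $e(\sigma)$ be its value on the rescaling by $e^{-\sigma/2}$.

Suppose that $e(\sigma)$ does not converge as $\sigma\to-\infty$. Choose $e_0<e_1$ strictly between its lower and upper limits, with $e_0$ outside the countable set above. There are intervals $[\sigma_j,\sigma_j']$ tending to $-\infty$ on which
\[
e\ge e_0,\qquad e(\sigma_j)=e_0,\qquad e(\sigma_j')=e_1 .
\]
Take a tangent flow along $\sigma_j$. Its entropy is nonincreasing, so $\sigma_j'-\sigma_j\to\infty$, and the entropy equals $e_0$ for $\sigma>0$. This gives a smooth expander of entropy $e_0$, a contradiction.

Thus $e$ converges, and $\mathcal E$ is constant along every tangent flow.
\end{proof}

\section{The main argument}

Let $\Omega$ be the set of expanders in Proposition \ref{expanding}. It is the limit set of $M^+_\tau$, so it is compact and connected. By local regularity and \eqref{ext}, for large $\tau$ the hypersurface $M_\tau^+$ is smooth in $B_{\tau^2}$, and its subsequential convergence is locally smooth.

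Apply Proposition \ref{family}, and set
\[
\theta(\tau)=P(M^+_\tau),\qquad W_\tau=W(\theta(\tau),q(\tau)),\qquad
\nu(\tau)=\sup_{B_{\tau^2}}\frac{|v|}{(1+r)^\beta}.
\]
In defining $\theta$ we cut off the integrals at radius $\tau$. The resulting errors are $O(e^{-\tau})$ and are absorbed in $h$. The velocity $v$ tends to zero locally, so $\nu\to0$ by Corollary \ref{boundary}.

\begin{lemma}\label{slow}
Suppose that $\nu(\tau_j)/h(\tau_j)\to\infty$ and $M^+_{\tau_j}\to E$. Along a subsequence, $v(\tau_j)/\nu(\tau_j)$ converges locally smoothly to a nonzero element $J\in\ker L_E$, with $J=O(e^{-r^2/5})$.
\end{lemma}

\begin{proof}
Choose $a>0$ small, and less than the absolute value of every nonzero eigenvalue of $L_E$. Let $\tau_j^*$ maximize $e^{-a|\tau-\tau_j|}\nu(\tau)$. Then $|\tau_j^*-\tau_j|=O(\log\tau_j)$ and
\[
\nu(\tau_j^*+s)\le e^{a|s|}\nu(\tau_j^*).
\]
For times between $\tau_j$ and $\tau_j^*$ we have the stronger bound
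\begin{equation}\label{between}
\nu(\tau)\le e^{-a|\tau-\tau_j^*|}\nu(\tau_j^*).
\end{equation}
The flow therefore moves by $o(1)$ between these times, and $M^+_{\tau_j^*+s}\to E$ for bounded $s$.

The velocity solves the linearized equation. After division by $\nu(\tau_j^*)$ it is $o(1)r^\beta$ on $r=\tau^2$, by Corollary \ref{boundary}. Use the barriers \eqref{barriers} as in Proposition \ref{follow}. For bounded $s$ we obtain
\[
\frac{|v(\tau_j^*+s)|}{\nu(\tau_j^*)}\le Ce^{a|s|}e^{-r^2/5}+o(1)(1+r)^\beta .
\]
A subsequence converges to a nonzero solution of $\partial_\sigma J=L_EJ$ on $\R$, whose norm in $L^2(e^{r^2/4})$ is $O(e^{a|\sigma|})$. By the choice of $a$, it is a constant element of $\ker L_E$. Hence $\nu(\tau_j^*+s)/\nu(\tau_j^*)\to1$ locally uniformly. By \eqref{between}, $\tau_j^*-\tau_j\to0$, and the lemma follows.
\end{proof}

\begin{lemma}\label{angle}
Let $k=|\nabla_\theta G(\theta,q)|$. There are $c,C>0$ such that for large $\tau$,
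\[
\nabla_\theta G\cdot\theta'\ge ck^2-Chk,\qquad|\theta'|\le C(k+h).
\]
\end{lemma}

\begin{proof}
Along any sequence with $M_\tau^+\to E$, also $W_\tau\to E$. Let $D$ be the difference of their graph functions over $E$ in $B_{\tau^2}$. We have
\[
\nabla_\theta G=P(M_\tau^+)-P(W_\tau).
\]
Subtracting \eqref{W} from the equation defining $v$ gives a linear equation $\mathcal A_\tau D=v$. The operators $\mathcal A_\tau$ converge locally to $\mathcal A_E$, where we identify graph variations with their normal components. On the ends they have the form $\mathcal L_+$, plus terms of finite rank with Gaussian decay. By Corollary \ref{boundary} and Proposition \ref{family}(3), $|D|\le Chr^\beta$ on $r=\tau^2$.

We claim that
\begin{equation}\label{D}
|D|\le C(\nu+h)(1+r)^\beta .
\end{equation}
Otherwise, divide $D$ by its weighted supremum along a sequence. By \eqref{barriers}, the quotient is bounded by $Ce^{-r^2/5}+o(1)(1+r)^\beta$. It converges to a nonzero element of $\ker\mathcal A_E$, which contradicts Proposition \ref{family}(1). From \eqref{D} and the definition of $\theta$ we get
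\begin{equation}\label{upper}
k+|\theta'|\le C(\nu+h).
\end{equation}

Now consider a sequence with $\nu/h\to\infty$. By Lemma \ref{slow} and \eqref{D}, after passing to a subsequence,
\[
v/\nu\to J,\qquad D/\nu\to D_\infty,\qquad\mathcal A_ED_\infty=J .
\]
The function $D_\infty$ decays by Lemma \ref{decay}. Pairing with $J\in\ker L_E$ gives
\[
-\delta P(D_\infty)\cdot\delta P(J)=\|J\|^2 .
\]
Moreover $\nabla_\theta G/\nu\to\delta P(D_\infty)$. Since $\tau=-\sigma$, we have $\theta'/\nu\to-\delta P(J)$. Hence
\[
\nabla_\theta G\cdot\theta'/\nu^2\to\|J\|^2>0 .
\]

It follows that there is a constant $M$ such that, at each large time, either $\nu\le Mh$ or $\nabla_\theta G\cdot\theta'\ge\nu^2/M$. In the first case the lemma follows from \eqref{upper}. In the second we may assume $\nu>Mh$, and then \eqref{upper} shows that $k$, $|\theta'|$ and $\nu$ are comparable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
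Choose a connected finite union of closed balls $Z$ that is a small neighborhood of $P(\Omega)$. The function $G$ is analytic near $Z\times\{0\}$, so its restriction to a smaller neighborhood is definable. By Corollary \ref{boundary}, $q\in K^l$. Lemma \ref{angle} and Proposition \ref{length} show that $\theta(\tau)$ converges. Thus $P(\Omega)$ is one point, and Proposition \ref{family}(2) shows that $\Omega$ is one expander. Theorem \ref{CSthm} gives uniqueness for negative times.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By the multiplicity one and compactness theorems of Bamler--Kleiner \cite[Theorems 1.2 and 1.7]{BK}, tangent flows of an almost regular flow in $\R^3$ are almost regular and have multiplicity one. In particular, they are smooth embedded surfaces at almost every time. This gives (R). Almost regular flows define unit-regular integral Brakke flows, so Theorem \ref{general} applies.
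\end{proof}

\section{Appendix}

We prove Propositions \ref{length} and \ref{approx}. The time variable is now $t$. A family of sets or functions is \emph{$K$-definable} if it is obtained by substituting elements of $K$ for the parameters of a definable family. Statements about germs are understood for large $t$. We write $\rho^\dagger=\rho'/\rho$, and $a\asymp b$ if $a=O(b)$ and $b=O(a)$.

We use cell decomposition, monotonicity and definable choice \cite{DM}, and the preparation theorem \cite{LR}. The last says that for a definable $\psi(s,p)$, the $s$-line splits into boundedly many intervals, on each of which $\psi$ is zero or is uniformly comparable to $a(p)|s-s_0(p)|^\kappa$, with $\kappa$ rational. Splitting further so that $\partial_s\psi$ is monotone, we obtain finite sets $Z_p$, depending definably on $p$, with
\begin{equation}\label{prep}
|\partial_s\psi|\le C|\psi|/\dist(s,Z_p).
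\end{equation}
Preparation also shows that the definable functions of finitely many germs realize only finitely many growth classes. That is, they contain no infinite sequence of germs tending to infinity in which each grows more slowly than every positive power of the previous one \cite[\S3]{DMM}.

\begin{lemma}\label{closure}
Let $y'=V(y,t)$, with $V$ being $K$-definable. Suppose that every $K$-definable family of sets either eventually contains $y(t)$ or eventually omits it. Then $y\in K^d$. In particular, $K$ is closed under integration, $\exp$ and $\log$.
\end{lemma}

\begin{proof}
By cell decomposition, $K$-definable functions of $y$ are eventually $C^1$. Their derivatives are again such functions. They form a Hardy field of the type over which $K$ is maximal, so they lie in $K$. If $y'\in K$, or if $y>0$ and $y^\dagger\in K$, then $y-c$ eventually has constant sign for every $c\in K$. This verifies the hypothesis in dimension one.
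\end{proof}

\subsection{A Lyapunov function}

Throughout, the parameter space is partitioned into finitely many definable cells, and vectors $u$ are tangent to a cell. A \emph{variation seminorm} is an expression
\[
\|u\|=\sum_j|d\psi_j(u)|,
\]
with finitely many bounded definable functions $\psi_j(p)$. If $p\in K^l$, then $\|p'\|$ is an integrable element of $K$.

\begin{lemma}\label{sections}
Let $F(z,p)$ be definable and $C^1$ near a definable set on which $z$ is bounded. The following estimates hold on this set.
\begin{enumerate}
\item There are finitely many nonvanishing definable functions $\psi_j(p)$ such that
\[
|\partial_pF\cdot u|\le C(|F|+|z||\nabla_zF|)\sum_j\big|d\log|\psi_j|(u)\big| .
\]
\item If $F$ is bounded, there is a variation seminorm such that
\[
|\partial_pF\cdot u|\le(1+|\nabla_zF|)\|u\| .
\]
If $F$ vanishes on the set, the term $1$ may be omitted.
\end{enumerate}
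\end{lemma}

\begin{proof}
Let $w(z,p)$ be the weight on the right side of the estimate. Along a definable section $z=\zeta(p)$, the estimate follows from
\[
\partial_pF=d(F\circ\zeta)-\nabla_zF\cdot d\zeta ,
\]
with the $\psi_j$ taken to be $F\circ\zeta$ and the coordinates of $\zeta$.

Suppose that $\partial_pF/w$ were unbounded in $z$ for an open set of $p$. We could then choose a definable family of sections $\zeta_\epsilon$ along which $|\partial_pF|>w/\epsilon$. But the derivatives of the corresponding functions $\log|\psi_j|$, or $\psi_j$, are bounded independently of $\epsilon$ outside a set of small measure. This follows from \eqref{prep} in case (1), and from bounded variation along lines in case (2). This is a contradiction.

Thus, after subdividing, the covectors $\partial_pF/w$ are bounded in $z$. Choose sections whose covectors form a basis of their span and have at least half the maximal volume. By Cramer's rule, every other covector is a combination of these with coefficients at most $2$. The cells of lower dimension are treated by induction.
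\end{proof}

Let $G(z,p)$ and $Z$ be as in Proposition \ref{length}, and put $k=|\nabla_zG|$.

\begin{lemma}\label{levels}
There are definable functions $c_1(p)<\dots<c_l(p)$, including the extreme values of $G$, such that the one nearest to $G(z,p)$ satisfies
\[
|G-c_i|\le C|z|k,\qquad|\partial_p(G-c_i)\cdot u|\le C|z|k\sum_j\big|d\log|\psi_j|(u)\big| ,
\]
for finitely many definable functions $\psi_j(p)$.
\end{lemma}

\begin{proof}
Let $\zeta(s,p)$ minimize $|z|k$ on $\{G=s\}$. Let the $c_i$ be the extreme values of $G$ and the exceptional points in \eqref{prep} for the coordinates of $\zeta$. Then
\[
1=\nabla_zG\cdot\partial_s\zeta\le Ck(\zeta)|\zeta|/\min_i|s-c_i| .
\]
This proves the first estimate. The second follows from Lemma \ref{sections}(1).
\end{proof}

\begin{lemma}\label{lyapunov}
There are variation seminorms $\|\cdot\|$ on the space of $p$, and $\|\cdot\|_1$ on the space of $(p,\kappa)$ with $\kappa>0$, that have the following property. Let $z(t)$, $p(t)$, $\kappa(t)$ be $C^1$ curves, with $(p,\kappa)$ in one cell, such that
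\[
\nabla_zG\cdot z'-k\|p'\|\ge ck(k-\kappa).
\]
Then on every time interval,
\[
c\int k\le C+c\int\kappa+\int\|(p,\kappa)'\|_1 .
\]
\end{lemma}

\begin{proof}
Let $\zeta(s,p)$ minimize $k$ on $\{G=s\}$. Let $\Psi_0(s,p)$ be the sum of the variations of the coordinates of $\zeta$ up to level $s$, ignoring its finitely many jumps. This function is bounded, definable and continuous in $s$. Off finitely many levels,
\[
\mu:=1/\partial_s\Psi_0\le k\qquad\text{on }\{G=s\}.
\]
Apply Lemma \ref{sections}(2) to $\Psi_0(G,p)$. After doubling the resulting seminorm, we get
\[
\frac d{dt}\Psi_0(G,p)\ge\frac{\nabla_zG\cdot z'-k\|p'\|}\mu .
\]

Define $\Psi(s,p,\kappa)$ by $\partial_s\Psi=1/\max(\mu,\kappa)$, with value zero at the lowest level. It is piecewise either affine or a translate of $\Psi_0$, so it is definable. It is also a bounded $1$-Lipschitz function of $\Psi_0$. Apply Lemma \ref{sections}(2) to this last function. We obtain
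\[
\frac d{dt}\Psi(G,p,\kappa)\ge\frac{ck(k-\kappa)}{\max(\mu,\kappa)}-\|(p,\kappa)'\|_1
\ge c(k-\kappa)-\|(p,\kappa)'\|_1 .
\]
The second inequality holds for either sign of $k-\kappa$, because $\mu\le k$.

It remains to consider the finitely many exceptional levels $G=a(p,\kappa)$. At almost every time on such a level, $(G-a)'=0$. The last part of Lemma \ref{sections}(2) then bounds $c(k-\kappa)$ by a variation seminorm. The derivative of $\Psi(a,p,\kappa)$ is bounded in the same way. After enlarging $\|\cdot\|_1$, the inequality holds almost everywhere. On the exceptional set of times, the continuous function $\Psi(G,p,\kappa)$ agrees with one of finitely many $C^1$ functions. We may therefore integrate the inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{length}]
Apply Lemma \ref{lyapunov} with
\[
\kappa=(h+\|p'\|+t^{-2})/c\in K .
\]
Both $\kappa$ and $\|(p,\kappa)'\|_1$ are integrable. Hence $k$, and so $|z'|$, is integrable.
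\end{proof}

\subsection{Approximation in the Hardy field}

We turn to Proposition \ref{approx}. Embed $g$ analytically and isometrically in a Euclidean space by the Janet--Cartan theorem. Extend $-f$ to be constant along normals, and replace the extension by a Taylor polynomial. In our application $b=O(t^{-\alpha})$, so this changes the equation by $O(t^{-4})$. In general we keep the analytic extension, which is definable. It thus suffices to treat
\[
x'=\nabla f(x)+O(t^{-4}),\qquad x\to0,
\]
in $\R^m$, with $f$ analytic near $0$. We may assume that $m\ge2$.

Let $S$ be the set of positive $\rho\in K$ for which $x=\gamma_\rho+O(\rho)$ with some $\gamma_\rho\in K^m$. It suffices to consider small bounded $\rho$. Suppose, for a contradiction, that $t^{-2}\notin S$.

For $\rho\in S$, the bounded curve $z=(x-\gamma_\rho)/\rho$ satisfies
\[
z'=\nabla_z\Big(\frac{f(\gamma_\rho+\rho z)}{\rho^2}-\frac{\gamma_\rho'\cdot z}\rho-\frac{\rho^\dagger|z|^2}2\Big)+O(t^{-2}).
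\]
Proposition \ref{length} gives
\begin{equation}\label{BV}
(x-\gamma_\rho)/\rho\ \text{ has finite length for every }\rho\in S .
\end{equation}
The next two lemmas contradict each other, and so complete the proof.

\begin{lemma}\label{nobest}
There is no $\gamma\in K^m$ such that $x-\gamma=O(\rho)$ for all $\rho\in S$.
\end{lemma}

\begin{proof}
Suppose that $\gamma$ exists. If some $(x-\gamma)/\rho$ has a nonzero limit, then $\rho$ is least in $S$ up to constants, and we add the corresponding multiple of $\rho$ to $\gamma$. We may therefore assume that $r=|x-\gamma|$ is $o(\rho)$ for all $\rho\in S$. For $\rho\notin S$, the ratio $r/\rho$ is unbounded.

We say that a statement holds \emph{near the cut} if it holds for $s\in[\rho_-,\rho_+]$, for some $\rho_+\in S$ and $t^{-2}\le\rho_-\notin S$. The set $S$ is invariant under multiplication by constants. So every $K$-definable function $\psi(s)$ is monotone and of constant sign near the cut, and it satisfies $|s\partial_s\psi|\le C|\psi|$ there. If $\psi$ is bounded, then $|s\partial_s\psi|\le\epsilon$ near the cut, for any given $\epsilon>0$.

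Put
\[
F(\xi)=f(\gamma+\xi)-\gamma'\cdot\xi,\qquad G(\omega,s)=F(s\omega)/s^2\quad(|\omega|=1),
\]
and write $x-\gamma=r\omega$. For $r\ge t^{-2}$,
\[
\omega'=\nabla_\omega G+O(t^{-2}),\qquad r^\dagger=2G+s\partial_sG+O(t^{-2}).
\]
Apply Lemma \ref{levels} on the sphere, and set
\[
g_i=c_{i+1}-c_i,\qquad\lambda_i=2c_i+s\partial_sc_i,\qquad X_i=\partial_t+\lambda_is\partial_s .
\]
Near the cut,
\begin{equation}\label{rates}
|\lambda_{i+1}-\lambda_i|\le Cg_i,\qquad|r^\dagger-\lambda_i|\le C(k+|G-c_i|+t^{-2}).
\end{equation}
Let $\|\cdot\|$ dominate the first seminorm of Lemma \ref{lyapunov}. Let it also dominate the seminorms of Lemma \ref{sections}(2) for the functions $(G-c_i)/g_i$ on $\{c_i\le G\le c_{i+1}\}$. Put $N_i=t^{-2}+\|X_i\|$. Near the cut,
\[
\|p'\|\le N_i+\epsilon|r^\dagger-\lambda_i|,\qquad|N_{i+1}-N_i|\le\epsilon g_i .
\]

\emph{Step 1: barriers.} Fix a large constant $M$, and then a small $\epsilon$. Call the $i$th gap \emph{wide} if $g_i\ge MN_i$ near the cut. For $\eta\in[\frac13,\frac23]$, on the level $G=c_i+\eta g_i$ we have $k\ge g_i/C$. If the gap is wide, then on this level
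\[
g_i\frac d{dt}\frac{G-c_i}{g_i}\ge k\big(k-C\|p'\|-Ct^{-2}\big)>0 .
\]
So near the cut, this level is crossed only upward. Choose one such barrier in each wide gap. The barriers divide the values of $G$ into \emph{blocks}.

Consider a time interval on which $r$ is near the cut and $G$ stays in the block of an index $j$. All the $N_i$ in this block are comparable, and $|G-c_j|\le C(k+N_j)$. Hence
\[
|r^\dagger-\lambda_j|\le C(k+N_j).
\]
We claim that
\begin{equation}\label{block}
\int(k+N_j)\le C_0 ,
\end{equation}
with $C_0$ independent of the time interval.

For each bounded $K$-definable function $\psi(s)$, near the cut we have
\[
\Big|\frac d{dt}\psi(r)-X_j\psi\Big|\le\epsilon(k+N_j),
\]
and $X_j\psi$ has constant sign. The integrals of $|X_j\psi|$ and of $|\psi(r)'|$ are therefore at most $C+C\epsilon\int(k+N_j)$. Apply this to the functions defining the two seminorms in Lemma \ref{lyapunov}, with $\kappa=CN_j$. That lemma gives $\int(k+N_j)\le C+C\epsilon\int(k+N_j)$, which proves \eqref{block}.

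\emph{Step 2: eventually $r>\rho_-$.} Suppose not. Then for all constants $a,L>1$, the function $r$ crosses the band $[a\rho_-,La\rho_-]$ infinitely often in both directions.

The germ $\lambda_i(a\rho_-)-\rho_-^\dagger$ is integrable, positive and non-integrable, or negative and non-integrable. Call this the \emph{type} of $i$. By monotonicity it is independent of $a$ for large $a$. Fix such an $a$, and put $\rho=a\rho_-$.

Suppose that $i$ and $i+1$ have different types. By \eqref{rates}, $g_i(\rho)$ is non-integrable and dominates a constant multiple of $|\lambda_i(\rho)-\rho^\dagger|$. Also $N_i(\rho)$ is at most an integrable germ plus $\epsilon|\lambda_i(\rho)-\rho^\dagger|$. So this gap is wide.

We extend its barrier to the region $r\le\rho$. There $z=(x-\gamma)/\rho$ satisfies $z'=\nabla\widetilde G+O(t^{-2})$, where
\[
\widetilde G(z)=F(\rho z)/\rho^2+\tfrac12\rho^\dagger(1-|z|^2).
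\]
On $|z|=1$ this function equals $G(\cdot,\rho)$. Choose the constant $\eta$ so that $c=c_i(\rho)+\eta g_i(\rho)$ is at distance at least $g_i(\rho)/C$ from each of the levels given by Lemma \ref{levels} for $\widetilde G$. On $\{\widetilde G=c\}$ we then have $|\nabla\widetilde G|\ge g_i(\rho)/C$, which is non-integrable. By Lemma \ref{sections}(2), $|\partial_t(\widetilde G-c)|$ is at most $|\nabla\widetilde G|$ times an integrable element of $K$. So this level too is crossed only upward.

The two pieces join continuously at $r=\rho$. The trajectory therefore eventually stays on one side of the combined barrier. It follows that whenever $r\ge\rho$ at a late time, $G$ lies in a block of one fixed type.

While $r$ remains in the band, $G$ visits each block at most once. By \eqref{block}, $\log(r/\rho)$ can then decrease by only a bounded amount, or else it can increase by only a bounded amount, according to the type. For large $L$ this contradicts the crossings in both directions.

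\emph{Step 3: conclusion.} Now $r$ stays near the cut, and $G$ eventually stays in one block. By \eqref{block}, $r^\dagger-\lambda_j(r)$ is integrable. If $\lambda_j$ is independent of $s$, then $r\asymp\exp\int\lambda_j\in K$.

Otherwise, preparation gives $|s\partial_s\lambda_j|\asymp as^\kappa$ near the cut. Here $\kappa\ne0$, since the functions in a definable family cannot be uniformly comparable to a logarithm on arbitrarily long intervals. Integrating from the appropriate endpoint and shrinking the interval, we find $\lambda_0\in K$ with $|\lambda_j-\lambda_0|\asymp as^\kappa$. The sign of $\lambda_j-\lambda_0$ is constant.

Multiply $(r/\exp\int\lambda_0)^{-\kappa}$ by an integrating factor that is bounded above and below. We obtain a positive function whose derivative has constant sign and is comparable to an element $\tilde a\in K$. This function is comparable to $1$, to $\int^t\tilde a$, or to $\int_t^\infty\tilde a$.

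In every case $r\asymp\rho$ for some $\rho\in K$. Then $\rho\in S$, which contradicts $r=o(\rho)$.
\end{proof}

\begin{lemma}\label{best}
There is $\gamma\in K^m$ such that $x-\gamma=O(\rho)$ for all $\rho\in S$.
\end{lemma}

\begin{proof}
Suppose not. Then $S$ has no least element up to constants, and we may choose $\gamma_\rho$ with $x-\gamma_\rho=o(\rho)$.

Call a $K$-definable set $Y$ \emph{close} if $\dist(x,Y)=O(\rho)$ for all $\rho\in S$. If $Y$ is not close, comparison with $\gamma_\rho$ shows that $\dist(x,Y)\ge\rho$ for some $\rho\in S$. Choose a close set of least dimension $d$. No point is close, so $d\ge1$. After decomposing and rotating, we may assume that the set is a graph $Y(y,t)$ of bounded slope over an open subset of $\R^d$.

No set of smaller dimension is close. Let $y(t)$ be the coordinate of the point of $Y$ nearest to $x$. Applying \eqref{prep} in each coordinate gives the following property.
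\begin{itemize}
\item[(G)] For every $K$-definable function $\psi(y)$, there is $\rho\in S$ such that $\psi$ is $C^2$ and $|\nabla\psi|\le C|\psi|/\rho$ on $B_\rho(y(t))$.
\end{itemize}
Applied to the derivatives of $Y$, this also justifies the use of the nearest point. Let $\eta_\rho\in K^d$ be the coordinate of the projection of $\gamma_\rho$. By (G), $\psi(y(t))$ is either zero or asymptotic to $\psi(\eta_\rho)\in K$, for all small $\rho\in S$.

Let $N(y,t)$ be a $K$-definable orthonormal normal frame, and write $x=Y+N\xi$. Then $\xi=o(\rho)$ for all $\rho\in S$. By (G), \eqref{BV} and Lemma \ref{sections}(2), the following have finite variation:
\[
\xi/\rho,\qquad(y-\eta_\rho)/\rho,\qquad\text{every bounded $K$-definable function of }y .
\]
Call a function \emph{negligible} if its quotient by every $\rho\in S$ is integrable.

\emph{Step 1: $y$ solves an equation $y'=V(y,t)+E$, with $V$ being $K$-definable and $E$ negligible.} For $\lambda\in\R$ put
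\[
G(\xi,y,\lambda)=f(Y+N\xi)-Y_t\cdot N\xi-\tfrac12\lambda|\xi|^2 .
\]
Write $Y_a=\partial_{y_a}Y$, and let primes denote total time derivatives. We substitute
\[
\nabla f=Y'+N'\xi+N\xi'+O(t^{-4}).
\]
Using $Y_a\cdot N=0$ and the antisymmetry of $N^T\partial_aN$, we obtain
\begin{align*}
\nabla_\xi G&=\xi'-\lambda\xi+O(|N'||\xi|+t^{-4}),\\
\partial_aG&=Y'\cdot Y_a+O\big(|N'||\xi|+|\nabla_yN||\xi||\xi'-\lambda\xi|+t^{-4}\big).
\end{align*}
Apply Lemma \ref{levels} on a ball in $\xi$. Suppose that the functions $\psi_j$ of that lemma satisfy (G) with a radius $\rho_1\in S$. Then, for some $i=i(t)$,
\begin{equation}\label{tangential}
Y'\cdot Y_a=\partial_ac_i+O\big(|\xi||\xi'-\lambda\xi|/\rho_1\big)+\text{negligible}.
\end{equation}
Since $(\xi'-\rho^\dagger\xi)/\rho$ is integrable, the error is negligible provided that
\begin{equation}\label{frame}
|\lambda-\rho^\dagger||\xi|^2/(\rho\rho_1)\ \text{ is integrable for all small }\rho\in S .
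\end{equation}

We now choose $\lambda$. Consider the cell boundaries and the exceptional sets in \eqref{prep} for the $\psi_j$, in the space of $(y,\lambda)$. Over a small ball about $y$, they form finitely many graphs $\lambda=\vartheta(y)$. Call $\vartheta$ \emph{separated} if there is $\mu\in K$ such that
\[
\vartheta\ge\mu\ \text{ and }\ e^{\int\mu}\in S,\qquad\text{or}\qquad
\vartheta\le\mu\ \text{ and }\ e^{\int\mu}\notin S .
\]

Suppose that all the graphs are separated. Choose $\rho_1\in S$ so that these inequalities hold on $B_{\rho_1}(y)$. Then choose $\rho_0\le\rho_1$ in $S$ so small that $\lambda=\rho_0^\dagger$ meets none of the graphs over this ball. Estimate \eqref{tangential} holds with this $\lambda$. The quantity in \eqref{frame} is $O(|(\rho/\rho_0)'|)$, which is integrable.

Suppose instead that some $\vartheta$ is not separated. Substitute $\lambda=\vartheta(y)$ in $G$ before applying Lemma \ref{levels}. For $\rho\in S$, the difference $\vartheta(y)-\rho^\dagger$ is asymptotic to a negative element $\mu\in K$. Since $\vartheta$ is not separated, $\rho e^{\int\mu/2}\in S$. Hence
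\[
|\lambda-\rho^\dagger||\xi|/\rho=O\big(|\mu|e^{\int\mu/2}\big),
\]
which is integrable. This gives \eqref{frame}. The additional term $|\nabla\vartheta||\xi|^2$ is negligible for the same reason, by (G) applied to $\vartheta-\rho^\dagger$.

In both cases, $y'=V_{i(t)}(y)+\text{negligible}$, where $V_i$ is defined by
\[
(Y_yV_i+Y_t)\cdot Y_a=\partial_ac_i .
\]
For each $\rho\in S$, consider the finitely many germs
\begin{equation}\label{Wrho}
|V_i(y)-\eta_\rho'-\rho^\dagger(y-\eta_\rho)|/\rho .
\end{equation}
Each is asymptotic to an element of $K$, and their minimum is integrable. So one of them is integrable. A single index $i$ occurs for arbitrarily small $\rho\in S$. For this index $y'-V_i(y)$ is negligible, and we set $V=V_i$.

Let $X=\partial_t+V\cdot\nabla_y$. By (G), $X\psi$ is integrable along $y$ for every bounded $K$-definable $\psi$. In particular, \eqref{Wrho} is integrable for every $\rho\in S$.

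\emph{Step 2: $\rho|D^2V|$ is integrable for some $\rho\in S$.} Put $M=|D^2V(y)|$, and suppose that every $M\rho$ is non-integrable. In this step we identify comparable germs. For a positive $K$-definable function $\rho$ of $y$ that is comparable to an element of $S$, set
\[
B(\rho)=|DV-(X\log\rho)I| .
\]
If we replace $\rho$ by a comparable element of $K$, then $X\log\rho$ changes by an integrable term.

Apply (G) to the entries of $DV-\rho^\dagger I$, and to the vector in \eqref{Wrho}. We get
\begin{equation}\label{pin}
B(\rho)/M\in S,\qquad\tilde h\rho/B(\rho)\in S\quad\text{for some integrable }\tilde h\in K .
\end{equation}
In particular $B(\rho)$ is non-integrable, so it is unaffected by the identification.

Let $A=\int M\rho$. The germ $M\rho/A^2$ is integrable, so every $\tilde\rho\le\rho$ in $S$ satisfies $\rho/\tilde\rho=O(A^2)$. Hence $\rho^\dagger-\tilde\rho^\dagger=O(A'/A)$. We claim that $B(\rho)=O(A'/A)$. If not, then $B(\tilde\rho)\asymp B(\rho)$ for all such $\tilde\rho$. Taking $\tilde\rho\le B(\rho)/M$ in \eqref{pin} gives $\tilde h/M\in S$, contrary to our assumption.

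Now define
\[
\rho_0=|DV|/M,\qquad\rho_{j+1}=B(\rho_j)/M,\qquad A_j=\int M\rho_j .
\]
By (G) and \eqref{pin}, all the $\rho_j$ lie in $S$. The claim gives
\[
A_j/C_j\le\rho_j/\rho_{j+1}\le C_jA_j^2,\qquad A_{j+1}=O(\log A_j).
\]
The ratios $\rho_j/\rho_{j+1}$ therefore realize infinitely many growth classes. But the parameters of $V$ lie in a finitely generated Hardy field, and all the $\rho_j$ are definable functions of $y$ and its generators. This is a contradiction.

\emph{Step 3: an exact solution.} Let $\mathcal V=Y_yV+Y_t$, and let $g=Y_y^TY_y$. Differentiating $\mathcal V\cdot Y_a=\partial_ac_i$ shows that $\partial_b\mathcal V\cdot Y_a$ is symmetric in $a$ and $b$. Also
\[
\partial_b\mathcal V=Y_y\partial_bV+XY_b ,
\]
and $XY_b$ is integrable. So $g\,DV$ is symmetric up to an integrable error.

By Step 2 and (G), there are $\rho_0\in S$ and a matrix $\mathcal Q$ over $K$, bounded and with bounded inverse, such that on $B_{\rho_0}(y)$
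\[
\mathcal Q\,DV\,\mathcal Q^{-1}=\Lambda+O(\tilde h).
\]
Here $\Lambda=\operatorname{diag}(\Lambda_j)$ has entries in $K$, and $\tilde h$ is integrable. The derivative $\mathcal Q'$ is also integrable. A curve $\tilde y=y+\mathcal Q^{-1}u$ solves $\tilde y'=V(\tilde y,t)$ exactly when
\[
u'=\Lambda u+R(u,t)-\mathcal QE .
\]
In this equation $R(0,t)=0$, and $R$ has an integrable Lipschitz constant on $|u|\le c\rho_0$.

Put $e_j=\exp\int\Lambda_j$. Decrease $\rho_0$ so that $\rho_0=o(e_j)$ whenever $e_j\in S$. Solve the $j$th equation by integrating from infinity if $e_j\in S$, and from a large time $t_0$ otherwise. The ratio $e_j/\rho_0$ is increasing in the first case and decreasing in the second. The resulting integral operator is therefore a contraction of a small ball in the norm $\sup_{t\ge t_0}|u|/\rho_0$.

Let $\rho\in S$ be smaller than $\rho_0$. Replace it on an initial interval by a constant multiple of $\rho_0$, so that the same monotonicity holds from $t_0$ on. Since $E$ is negligible, the same contraction estimate bounds all the Picard iterates in the norm $\sup|u|/\rho$. Thus $\tilde y-y=O(\rho)$ for every $\rho\in S$.

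By (G), each $K$-definable set either eventually contains $\tilde y$ or eventually omits it. Lemma \ref{closure} gives $\tilde y\in K^d$. Then $Y(\tilde y)\in K^m$ is a close point, which is a contradiction.
\end{proof}

\end{document}
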